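\documentclass{amsart}

\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\cG{\mathcal{G}}
\newcommand\cV{\mathcal{V}}
\newcommand\one{\mathbf{1}}
\newcommand\en{\mathrm{en}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\NC}{NC}
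\DeclareMathOperator{\Mob}{Mob}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\begin{document}

\title{On extended states for the Anderson model on hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Anderson model at weak disorder has absolutely continuous spectrum on the standard Cayley graph of every closed orientable surface group of genus at least two, and on all but finitely many regular tilings of the hyperbolic plane. The single-site law may be any absolutely continuous law with small support. From genus three on, the entire spectrum is purely absolutely continuous. As in the recent counterexamples to the unification of free entropy, structure that moments cannot detect is controlled by entropy, written as an integral of Fisher information. A free cumulant estimate handles the case of zero disorder in large genus.
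\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical motivation}

The Anderson model \cite{And} on a graph is the operator $H=A+V$, where $A$ is the adjacency operator and $V$ is an i.i.d.\ potential. For a bounded single-site density and strong disorder, the spectrum is pure point on every graph of bounded degree \cite{AM}. The \emph{extended states problem} asks for absolutely continuous spectrum when the disorder is weak.

Klein \cite{Kle} solved this problem for regular trees, and other proofs were given in \cite{ASW,FHS}. Aizenman and Warzel \cite{AW13} found that delocalization on a tree is driven by rare resonances and is governed by the $\ell^1$ norm of the Green function. They also showed that for weak bounded disorder it reaches the edges of the spectrum \cite{AW11}. Mobility edges on trees of large degree were established in \cite{AL}. There are extensions to trees of finite cone type \cite{KLW}, to products of a tree with a finite graph \cite{KS}, and to antitrees \cite{Sad}. These arguments rely on a recursion for the Green function that closes in finitely many variables. The criteria of \cite{AW16} apply to general graphs, but they require further estimates as input and yield only continuous spectrum.

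The regular tilings of the hyperbolic plane are the natural next case. They grow exponentially, as trees do, but they are one-ended, so the recursion is not available. They have been built from superconducting circuits \cite{KFH}, and numerical work indicates a localization transition at positive disorder \cite{CMB}. To our knowledge, absolutely continuous spectrum has not been proved for the Anderson model on any of them.

Our approach to zero disorder comes from Jekel's analysis \cite{Jek} of OpenAI's example \cite{OAI} separating Voiculescu's two free entropies. In that example, many random matrices share a faint block decomposition. A series in free cumulants shows that the moments barely register it. Nevertheless it has a definite cost in classical entropy, which is the integral of the Fisher information along a Gaussian flow. Localization is also hidden from moments, since these determine only the density of states. We show that entropy detects it as well.

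\subsection{Main results}

\begin{assumption}\label{ass: general}
Let $\cG$ be a connected $d$-regular graph with vertex set $\cV$, root $o$, and adjacency operator $A$ on $\ell^2(\cV)$. Assume that a group $\Gamma$ of automorphisms acts transitively on $\cV$ with finite stabilizers, and that $\cG$ is nonamenable, meaning $\norm{A}<d$. Let $(V_x)_{x\in\cV}$ be i.i.d.\ with an absolutely continuous law $\nu$ supported in $[-W,W]$, and let $H=A+V$.
\end{assumption}

\begin{assumption}\label{ass: tiling}
Let $p,q\geq3$ with $(p-2)(q-2)>4$. Let $\cG$ be the graph $\{p,q\}$ of the tiling of the hyperbolic plane by regular $p$-gons, with $d=q$ of them at each vertex. Set
\begin{equation}\label{eq: constants}
\iota=(q-2)\sqrt{1-\frac{4}{(p-2)(q-2)}},\qquad
\kappa=\max\left(\frac{4q}{q-\iota}-q-2,\ q-24\right).
\end{equation}
\end{assumption}

These graphs satisfy the conditions in Assumption \ref{ass: general}; for nonamenability see \eqref{eq: norm}. The graph $\{4g,4g\}$ is the Cayley graph of the genus $g$ surface group with its standard generators.

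\begin{theorem}\label{thm: main}
Under Assumptions \ref{ass: general} and \ref{ass: tiling}, suppose $W<\kappa$. Then almost surely $H$ has no singular spectrum in
\[
I=(-\kappa+W,\ \kappa-W).
\]
Furthermore:
\begin{enumerate}[(1)]
\item For $p=q=4g$ with $g\geq2$, and for all but finitely many other pairs $(p,q)$, there is $W_0>0$ such that $I$ meets $\spec(H)$ whenever $W<W_0$. Hence $H$ then has absolutely continuous spectrum.
\item If $p=q=4g$ with $g\geq3$, or if $q\geq43$, then $\norm{A}<\kappa$. For $2W<\kappa-\norm{A}$, the entire spectrum of $H$ is almost surely purely absolutely continuous.
\end{enumerate}
\end{theorem}

Together with \cite{AM}, this shows that for the uniform law on $[-W,W]$ the spectral type on these graphs changes as $W$ increases. We deduce Theorem \ref{thm: main} from a criterion that makes no reference to planarity.

\begin{theorem}\label{thm: criterion}
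Under Assumption \ref{ass: general}, let $I$ be an open interval. Suppose that for each $E\in I$ there is a constant $c>0$ such that almost surely
\begin{equation}\label{eq: ell1}
\norm{(H-E)\psi}_1\geq c\norm{\psi}_1\quad\text{for all }\psi\in\ell^1(\cV).
\end{equation}
Then almost surely $H$ has no singular spectrum in $I$.
\end{theorem}

\begin{corollary}\label{cor: groups}
Let $\Gamma$ be a finitely generated group with a nonabelian free subgroup, and let $W>0$. Then $\Gamma$ has a Cayley graph on which, for every absolutely continuous $\nu$ on $[-W,W]$, the spectrum of $H$ is almost surely purely absolutely continuous.
\end{corollary}

These results use the randomness of $V$ and say nothing about $A$ itself. For zero disorder we prove the following, which to our knowledge is also new.

\begin{theorem}\label{thm: clean}
For all sufficiently large $g$, the adjacency operator of $\{4g,4g\}$ has purely absolutely continuous spectrum, and its spectral measure at $o$ has bounded density.
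\end{theorem}

\begin{remark}
Theorem \ref{thm: main} leaves out finitely many tilings, among them $\{7,3\}$ and $\{8,3\}$. In genus two it covers only the energies $|E|<\sqrt{32}-2-W$. We do not treat unbounded or singular laws $\nu$.
\end{remark}

\subsection{Proof techniques}

We use two estimates; the first has an analog in \cite{Jek}, and the second is adapted from that paper:
\begin{enumerate}[(1)]
\item the entropy estimate, which detects hidden structure and leads to Theorem \ref{thm: criterion};
\item the cumulant estimate, which controls the moments and leads to Theorem \ref{thm: clean}.
\end{enumerate}

For (1), consider the random field $a_x=\norm{(H-E-i\eta)^{-1}\delta_x}$. If there is singular spectrum at $E$, then resonances force the mean of $a_x$ to be carried by rare vertices as $\eta\to0$. This is the mechanism of \cite{AW13}. The projection onto those rare vertices plays the part of the hidden block structure in \cite{Jek}. A spectral gap alone would not exclude it: there are finite graphs of large girth and nearly optimal gap that carry sparse eigenvectors \cite{AGS}.

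We therefore bias the law of the noise by a local average of $a$ around $x$, and write the entropy of this bias as an integral of Fisher information. The Fisher information is a sum over the coordinates of the noise, so it tells us \emph{where} in the graph the entropy is spent. If the mean of $a_x$ is carried by rare events, the total is large, while the biases at adjacent vertices have bounded relative entropy. Normalizing gives cutoff functions that vary slowly. They cut the resolvent into approximate $\ell^1$ eigenfunctions, contradicting \eqref{eq: ell1}. There is no finite model here, so mass transport takes the place of the union bound in \cite[\S4]{Jek}.

Distributing entropy over independent coordinates to obtain expansion is an idea of Cs\'oka, Harangi and Vir\'ag \cite{CHV}. Our cutoffs are a Gaussian version of the entropy support maps of Fr\k{a}czyk \cite{Fra}, who showed that sparse factors of i.i.d.\ resemble finite sets. We prove directly what we need.

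For (2), we follow \cite[\S3]{Jek} in bounding all the free cumulants of a concrete model by counting partitions, and then inserting the bounds into the Stein identity. The count now involves the simple cycles of the graph.

\subsection{Organization}

\begin{itemize}
\item \S\ref{sec: prelim} collects facts about resolvents, entropy, and cumulants.
\item \S\ref{sec: detection} shows that $a_x$ is comparable to its mean.
\item \S\ref{sec: example} gives the expansion and cumulant bounds for tilings.
\item \S\ref{sec: conclusion} assembles the proofs of the theorems.
\end{itemize}

\section{Preliminaries}\label{sec: prelim}

We use the mass transport principle \cite[Chapter 8]{LP}: under Assumption \ref{ass: general}, every $\Gamma$-invariant function $F:\cV\times\cV\to[0,\infty]$ satisfies
\begin{equation}\label{eq: mtp}
\sum_{v}F(o,v)=\sum_{x}F(x,o).
\end{equation}

\subsection{Resolvents and rank-one perturbations}

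\begin{notation}
For $z=E+i\eta$ with $0<\eta\leq1$, write
\[
u_x=(H-z)^{-1}\delta_x,\qquad G(y,x)=\ip{\delta_y,u_x},\qquad a_x=\norm{u_x}_2,\qquad m=\E a_o,\qquad r_x=\frac{a_x}{m}.
\]
All of these depend on $z$. With $C_0=d+W+|E|+1$, we have $1/C_0\leq a_x\leq1/\eta$.
\end{notation}

Applying the resolvent to $(H-z)\delta_y$ gives
\begin{equation}\label{eq: eigen}
\sum_{x\sim y}u_x+(V_y-z)u_y=\delta_y.
\end{equation}
If primes denote the result of replacing the single value $V_y$ by $V_y'$, the resolvent identity gives
\begin{equation}\label{eq: rank one}
u_x-u_x'=(V_y'-V_y)\,G'(y,x)\,u_y=(V_y'-V_y)\,G(y,x)\,u_y'.
\end{equation}
Taking $x=y=o$ shows that neither $u_o/G(o,o)$ nor $V_o-1/G(o,o)$ depends on $V_o$. Thus
\begin{equation}\label{eq: cavity}
G(o,o)=\frac{1}{V_o-\Sigma(z)},\qquad a_o=\frac{\widehat a(z)}{|V_o-\Sigma(z)|},
\end{equation}
where $\Sigma(z)$ and $\widehat a(z)$ are functions of $(V_x)_{x\neq o}$.

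\begin{observation}\label{obs: regular}
Call $E$ \emph{regular} if almost surely, for all $x,y$, the limit of $G(y,x)$ as $\eta\downarrow0$ exists and is finite and nonzero. Almost every $E$ is regular. Indeed, $z\mapsto G(y,x)$ is the Borel transform of a finite signed measure, hence a quotient of bounded analytic functions on the upper half-plane. It is not identically zero, because $\ip{\delta_y,H^k\delta_x}>0$ for $k=\dist(x,y)$. Such a function has finite nonzero boundary values almost everywhere, and Fubini's theorem applies.
\end{observation}

\begin{proposition}[See \cite{SW}]\label{prop: averaging}
Fix $(V_x)_{x\neq o}$, and let $\mu_v$ be the spectral measure of $H$ at $\delta_o$ when $V_o=v$. Then $\int_\R\mu_v(B)\,dv$ equals the Lebesgue measure of $B$ for every Borel set $B$. The singular part of $\mu_v$ is carried by $\{E:\Sigma(E+i0)=v\}$.
\end{proposition}

\subsection{Entropy and Fisher information}

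Let $(B_v)_{v\in\cV}$ be independent Brownian motions on $[0,1]$, with filtration $(\mathcal F_t)$. We realize $V_v$ as a fixed function of $B_v(1)$. A family $(\varphi_x)_{x\in\cV}$ of random variables is \emph{equivariant} if, for $\gamma\in\Gamma$, replacing every $B_v$ by $B_{\gamma v}$ turns $\varphi_x$ into $\varphi_{\gamma x}$. For a predictable process $b=(b(v,t))$, write
\[
\norm{b}_{\en}^2=\sum_v\int_0^1b(v,t)^2\,dt,\qquad \int b\,dB=\sum_v\int_0^1b(v,t)\,dB_v(t).
\]
Both quantities are random. By martingale representation, each bounded real $\mathcal F_1$-measurable $f$ equals $\E f+\int\beta\,dB$ for a unique $\beta$ with $\E\norm{\beta}_{\en}^2<\infty$.

Suppose in addition that $\E f=1$ and that $f$ is bounded below by a positive constant. The \emph{F\"ollmer drift} of $f$ is $b(v,t)=\beta(v,t)/\E[f\mid\mathcal F_t]$. The next lemma is standard \cite{Fol,Leh}. For $f'=1$, its second identity is the stochastic form of the de Bruijn identity used in \cite{Jek}, with the drift in the role of the score function.

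\begin{lemma}\label{lem: drift}
Let $f,f'$ be two such densities with drifts $b,b'$, and let $L>0$. Then
\begin{align}
\E\norm{b}_{\en}^2&=-2\,\E\log f,\label{eq: drift 1}\\
\E\bigl[f\norm{b-b'}_{\en}^2\bigr]&=2\,\E\bigl[f\log(f/f')\bigr],\label{eq: drift 2}\\
\E\bigl[f^2\one_{\norm{b}_{\en}^2\leq L}\bigr]&\leq e^L.\label{eq: drift 3}
\end{align}
\end{lemma}

\begin{proof}
The densities are bounded above and below, so $\norm{b}_{\en}$ and $\norm{b'}_{\en}$ are square integrable under both $\PP$ and $f\,d\PP$. It\^o's formula gives $\log f=\int b\,dB-\frac12\norm{b}_{\en}^2$, and \eqref{eq: drift 1} follows. By Girsanov's theorem, the processes $\widetilde B_v(t)=B_v(t)-\int_0^tb(v,s)\,ds$ are independent Brownian motions under $f\,d\PP$. Since
\[
\log(f/f')=\int(b-b')\,d\widetilde B+\tfrac12\norm{b-b'}_{\en}^2,
\]
we obtain \eqref{eq: drift 2}. Finally, $f^2\exp(-\norm{b}_{\en}^2)$ is the stochastic exponential of $2\int b\,dB$. It has mean at most one, which gives \eqref{eq: drift 3}.
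\end{proof}

We also need the well-known spectral gap for factors of i.i.d.; compare \cite{LN}.

\begin{lemma}\label{lem: gap}
Every bounded real equivariant family satisfies
\[
2(d-\norm{A})\Var(\varphi_o)\leq\sum_{y\sim o}\E(\varphi_o-\varphi_y)^2.
\]
\end{lemma}

\begin{proof}
Write $\varphi_x=\E\varphi_x+\int\beta_x\,dB$ and $s(x,v)=(\E\int_0^1\beta_x(v,t)^2dt)^{1/2}$. By uniqueness, $s$ is $\Gamma$-invariant. Put $\psi(x)=s(x,o)$. The It\^o isometry and \eqref{eq: mtp} give $\Var(\varphi_o)=\norm{\psi}_2^2$. Together with the triangle inequality, they also give
\[
\sum_{y\sim o}\E(\varphi_o-\varphi_y)^2\geq\sum_{y\sim o}\sum_v\bigl(s(o,v)-s(y,v)\bigr)^2=\sum_x\sum_{y\sim x}\bigl(\psi(x)-\psi(y)\bigr)^2=2\ip{\psi,(d-A)\psi}.\qedhere
\]
\end{proof}

\subsection{Non-crossing partitions and cumulants}

We use the following facts from \cite{NS}. The lattice $\NC(\ell)$ of non-crossing partitions has at most $4^\ell$ elements, and its M\"obius function $\Mob$ is bounded by $4^\ell$ in absolute value. The Kreweras complement $\pi\mapsto\pi^c$ reverses the order, so $\Mob(\pi,1_\ell)=\Mob(0_\ell,\pi^c)$. The free cumulants for a trace $\tau$ are
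\begin{equation}\label{eq: cumulant}
K_\ell(X_1,\dots,X_\ell)=\sum_{\pi\in\NC(\ell)}\Mob(\pi,1_\ell)\prod_{P\in\pi}\tau\Bigl(\prod_{i\in P}X_i\Bigr),
\end{equation}
with inner products of operators taken in increasing order. Write $K_\ell(X)=K_\ell(X,\dots,X)$. For bounded self-adjoint $X$ and large $|z|$, the Cauchy transform $\mathcal C(z)=\tau((z-X)^{-1})$ satisfies
\begin{equation}\label{eq: Stein}
z\,\mathcal C(z)=1+\sum_{\ell\geq1}K_\ell(X)\,\mathcal C(z)^\ell.
\end{equation}
This is the Stein identity of \cite[\S3.1]{Jek} applied to a resolvent.

\section{Detection of rare resonances}\label{sec: detection}

In this section Assumption \ref{ass: general} is in force, $E$ is an energy satisfying \eqref{eq: ell1}, and $0<\eta\leq\min(1,c/2)$. Constants do not depend on $\eta$.

\subsection{Upper bound on the resolvent}

\begin{observation}\label{obs: vector}
For a complex Hilbert space $\mathcal K$ and $\psi\in\ell^1(\cV;\mathcal K)$, we have $\norm{(H-z)\psi}_1\geq\frac c2\norm{\psi}_1$. For $\mathcal K=\C$ this follows from \eqref{eq: ell1}. In general, let $\xi$ be a complex isonormal Gaussian process on $\mathcal K$, independent of $V$. Apply the scalar case to $x\mapsto\xi(\psi(x))$ and average over $\xi$. The mean of $|\xi(u)|$ is a fixed multiple of $\norm{u}$.
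\end{observation}

The main step is that the variables $r_o$, which have mean one, are uniformly integrable.

\begin{proposition}\label{prop: UI}
There is a constant $C$ such that $\E[r_o\one_{r_o>T}]\leq C/\sqrt{\log T}$ for all $T\geq e^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: the biased laws.} Let $Z=\sum_y(2d)^{-\dist(o,y)}$, so that $1\leq Z\leq2$, and set
\[
f_x=\frac1Z\sum_y(2d)^{-\dist(x,y)}\,r_y.
\]
This is an equivariant family of bounded probability densities. It satisfies
\begin{equation}\label{eq: f bounds}
\frac{1}{C_0m}\leq r_x\leq2f_x,\qquad f_x\leq2d\,f_y\quad\text{for }x\sim y.
\end{equation}
Let $b_x$ be the drift of $f_x$ and let $\mathcal E_x=\norm{b_x}_{\en}^2$. By \eqref{eq: drift 1} and \eqref{eq: drift 2},
\begin{equation}\label{eq: energy}
\E\,\mathcal E_o\leq2\log(2C_0m)\leq4C_0m,\qquad
\E\bigl[f_o\norm{b_o-b_y}_{\en}^2\bigr]\leq2\log(2d)\quad\text{for }y\sim o.
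\end{equation}

\emph{Step 2: the cutoffs.} Fix $L\geq1$ and define
\[
e_x(v)=\Bigl(\int_0^1b_x(v,t)^2\,dt\Bigr)^{1/2},\qquad \chi_x(v)=\frac{e_x(v)^2}{\mathcal E_x+L}.
\]
Then $\norm{\chi_x}_1=\mathcal E_x/(\mathcal E_x+L)\leq1$. We claim that
\begin{equation}\label{eq: slow}
\norm{\chi_x-\chi_y}_1\leq\frac{2}{\sqrt L}\norm{b_x-b_y}_{\en}.
\end{equation}
Let $\widehat e_x$ be the unit vector in the direction of $(e_x,\sqrt L)\in\ell^2(\cV)\oplus\R$, so that $\chi_x(v)=\widehat e_x(v)^2$. By Cauchy--Schwarz, $\norm{\chi_x-\chi_y}_1\leq2\norm{\widehat e_x-\widehat e_y}_2$. Normalization is $L^{-1/2}$-Lipschitz on vectors of length at least $\sqrt L$, and $\norm{e_x-e_y}_2\leq\norm{b_x-b_y}_{\en}$. This proves \eqref{eq: slow}.

\emph{Step 3: cutting the resolvent.} Define $\psi:\cV\to\ell^2(\cV)$ by $\psi(x)=\chi_x(o)\,u_x$. By uniqueness of the drifts, the joint law of the variables $a_x$ and $\chi_x(v)$ is $\Gamma$-invariant. So \eqref{eq: mtp} gives $\E\sum_x\chi_x(o)=\E\norm{\chi_o}_1\leq1$, and $\psi$ is almost surely summable. By \eqref{eq: eigen},
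\[
\bigl((H-z)\psi\bigr)(y)=\chi_y(o)\,\delta_y+\sum_{x\sim y}\bigl(\chi_x(o)-\chi_y(o)\bigr)u_x.
\]
Observation \ref{obs: vector} now yields
\[
\frac c2\sum_x\chi_x(o)\,a_x\leq\sum_y\chi_y(o)+\sum_xa_x\sum_{y\sim x}|\chi_x(o)-\chi_y(o)|.
\]
Take expectations, apply \eqref{eq: mtp} to each of the three sums, and divide by $m$:
\[
\frac c2\,\E\bigl[r_o\norm{\chi_o}_1\bigr]\leq\frac{\E\norm{\chi_o}_1}{m}+\sum_{y\sim o}\E\bigl[r_o\norm{\chi_o-\chi_y}_1\bigr]
\leq\frac{4C_0}{L}+4d\sqrt{\frac{2\log(2d)}{L}}.
\]
The last inequality uses $\norm{\chi_o}_1\leq\mathcal E_o/L$ for the first term. For the second it uses $r_o\leq2f_o$, \eqref{eq: slow}, and Cauchy--Schwarz. In both cases we then apply \eqref{eq: energy}.

\emph{Step 4: the tail bound.} On the event $\mathcal E_o>L$ we have $\norm{\chi_o}_1\geq1/2$. Hence $\E[r_o\one_{\mathcal E_o>L}]\leq C_1/\sqrt L$ for a constant $C_1$. On the complementary event we use \eqref{eq: drift 3}, which gives
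\[
\E[r_o\one_{r_o>T}]\leq\frac{C_1}{\sqrt L}+\frac1T\,\E\bigl[r_o^2\one_{\mathcal E_o\leq L}\bigr]\leq\frac{C_1}{\sqrt L}+\frac{4e^L}{T}.
\]
Choose $L=\frac12\log T$.
\end{proof}

\subsection{Lower bound on the resolvent}

We first compare the values of $a$ at two vertices.

\begin{lemma}\label{lem: Harnack}
If $E$ is regular, then for all $x,y\in\cV$,
\[
\lim_{\varepsilon\downarrow0}\limsup_{\eta\downarrow0}\PP(a_x<\varepsilon a_y)=0.
\]
\end{lemma}

\begin{proof}
Replace $V_y$ by an independent copy $V_y'$. By \eqref{eq: rank one},
\[
a_x+a_x'\geq\theta_\eta\max(a_y,a_y'),\qquad\text{where }\theta_\eta=|V_y-V_y'|\min\bigl(|G(y,x)|,|G'(y,x)|\bigr).
\]
So if both $a_x<\varepsilon a_y$ and $a_x'<\varepsilon a_y'$, then $\theta_\eta<2\varepsilon$. Given $(V_v)_{v\neq y}$, these two events are independent and equally likely. Jensen's inequality gives
\[
\PP(a_x<\varepsilon a_y)^2\leq\PP(\theta_\eta<2\varepsilon).
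\]
Since $E$ is regular and $\nu$ has no atoms, $\theta_\eta$ almost surely has a positive limit as $\eta\downarrow0$.
\end{proof}

\begin{proposition}\label{prop: lower}
If $E$ is regular, then $\lim_{\varepsilon\downarrow0}\limsup_{\eta\downarrow0}\PP(r_o\leq\varepsilon)=0$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop: UI}, fix $T$ with $\E[r_o\one_{r_o>T}]\leq1/4$ for all $\eta$. Since $\E r_o=1$, we get $\PP(r_o\geq1/2)\geq1/(4T)$.

For $0<s<1$, let $\varphi_x=\min(1,r_x)^s$. Then $\varphi_o\geq1/2$ when $r_o\geq1/2$, and $\varphi_o\leq1/4$ when $r_o\leq4^{-1/s}$. Computing the variance with two independent copies, we find
\[
\Var(\varphi_o)\geq\frac{1}{64T}\,\PP\bigl(r_o\leq4^{-1/s}\bigr).
\]
On the other hand, $|\varphi_o-\varphi_y|\leq\min(1,s|\log(a_o/a_y)|)$. Lemmas \ref{lem: Harnack} and \ref{lem: gap} therefore give $\lim_{s\downarrow0}\limsup_{\eta\downarrow0}\Var(\varphi_o)=0$.
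\end{proof}

\section{Bounds for the main example}\label{sec: example}

\subsection{Lower bound in $\ell^1$}

For a finite set $F$ of vertices, let $N(F)$ be the set of vertices having a neighbor in $F$, and let $e(F)$ be the number of edges with both ends in $F$. Put $h=\inf|N(F)|/|F|$, taken over nonempty finite $F$. Part (1) below is familiar from compressed sensing \cite{BGIKS}.

\begin{lemma}\label{lem: expansion}
The following hold in any $d$-regular graph.
\begin{enumerate}[(1)]
\item $\norm{A\psi}_1\geq(2h-d)\norm{\psi}_1$ for all $\psi\in\ell^1$.
\item If $e(F)\leq\alpha|F|$ for all finite $F$, then $h\geq d/\alpha-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $|(A\psi)(y)|\geq2\max_{x\sim y}|\psi(x)|-\sum_{x\sim y}|\psi(x)|$. Sum over $y$ and use
\[
\sum_y\max_{x\sim y}|\psi(x)|=\int_0^\infty\bigl|N(\{|\psi|>t\})\bigr|\,dt\geq h\norm{\psi}_1.
\]

(2) Write $N=N(F)$. There are $d|F|$ adjacent pairs $(x,y)\in F\times N$. An edge accounts for two of them only if both its ends lie in $F\cap N$. Hence $d|F|\leq e(F\cup N)+e(F\cap N)\leq\alpha(|F|+|N|)$.
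\end{proof}

Now let $\cG=\{p,q\}$. By \cite{HJL,HS}, the number $\iota$ in \eqref{eq: constants} is its edge isoperimetric constant, that is, $\iota=\inf_F(q|F|-2e(F))/|F|$. The Cheeger inequality $\norm{A}^2\leq q^2-\iota^2$ of \cite{Moh} then gives
\begin{equation}\label{eq: norm}
\norm{A}^2\leq q^2-\iota^2=4q-4+\frac{4(q-2)}{p-2}.
\end{equation}
In particular, $\norm{A}<q$ and $\norm{A}\leq\sqrt{8q}$. When $p=q$, we have $\iota^2=q^2-4q$ and $\norm{A}\leq2\sqrt q$.

\begin{observation}\label{obs: Euler}
Suppose a simple cycle of length $\ell$ in $\{p,q\}$ bounds a disc with $n$ interior vertices, $k$ edges in total, and $j$ faces. Then
\[
pj=2k-\ell,\qquad (n+\ell)-k+j=1,\qquad 2k\geq qn+2\ell.
\]
Eliminating $j$ and $k$ gives
\begin{equation}\label{eq: Euler}
\ell\geq p+\frac{(p-2)(q-2)-4}{2}\,n.
\end{equation}
\end{observation}

\begin{proposition}\label{prop: tiling}
Under Assumption \ref{ass: tiling}, $\norm{A\psi}_1\geq\kappa\norm{\psi}_1$ for all $\psi\in\ell^1(\cV)$.
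\end{proposition}

\begin{proof}
Lemma \ref{lem: expansion} with $\alpha=(q-\iota)/2$ gives the first term in the definition of $\kappa$. For the second we may assume $q>24$, and it suffices to show $h\geq q-12$.

By \eqref{eq: Euler}, a $4$-cycle encloses no vertex. So two distinct vertices have at most two common neighbors. Let $n(y)$ be the number of neighbors of $y$ in $F$. Then
\[
q|F|-|N(F)|=\sum_{y\in N(F)}(n(y)-1).
\]
By planarity, the terms with $y\in F$ contribute at most $2e(F)\leq6|F|$. For the other terms, take the bipartite graph of edges between $F$ and $N(F)\setminus F$, and contract each $y\in N(F)\setminus F$ into one of its neighbors. The result is a loopless planar multigraph on $F$ with $n(y)-1$ edges for each such $y$. Its edge multiplicities are at most two, so it has at most $6|F|$ edges. Altogether $q|F|-|N(F)|\leq12|F|$.
\end{proof}

\subsection{Upper bound on free cumulants}

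This subsection is used only for Theorem \ref{thm: clean}. Let $S$ be a finite symmetric generating set of a group, with $1\notin S$. Identify $A$ with $\sum_{s\in S}\lambda(s)$, where $\lambda$ is the regular representation, and let $\tau$ be the canonical trace.

Call a nonempty word in $S$ \emph{simple} if it represents $1$ and no nonempty proper contiguous subword does. The simple words of length two are the words $ss^{-1}$. The longer ones trace out simple cycles.

\begin{proposition}\label{prop: cumulants}
Suppose that for each $\ell\geq3$ there are at most $\Lambda^\ell$ simple words of length $\ell$. Then
\[
|K_\ell(A)|\leq\bigl(256\max(\Lambda,\norm{A}^{1/2})\bigr)^\ell\qquad\text{for }\ell\geq3.
\]
\end{proposition}

\begin{proof}
For $w=s_1\cdots s_\ell$, let $K(w)=K_\ell(\lambda(s_1),\dots,\lambda(s_\ell))$, so that $K_\ell(A)=\sum_wK(w)$. Call $\pi\in\NC(\ell)$ \emph{admissible} if the product of the letters in each block is $1$. By \eqref{eq: cumulant}, $K(w)$ is the sum of $\Mob(\pi,1_\ell)$ over admissible $\pi$. Hence $|K(w)|\leq16^\ell$, and $K(w)=0$ unless $w$ represents $1$. We will count the words with $K(w)\neq0$.

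\emph{Step 1: a sum over chords.} Suppose $w$ represents $1$. Draw a convex $\ell$-gon with corners indexed by $\mathbb Z/\ell$, in which side $i$ joins corners $i-1$ and $i$. Label corner $i$ by $x_i=s_1\cdots s_i$. View $\pi$ as a partition of the sides and $\pi^c$ as a partition of the corners.

The partition $\pi$ is admissible exactly when the labels are constant on the blocks of $\pi^c$. Indeed, two corners in one block of $\pi^c$ cut off a union of blocks of $\pi$, which gives one direction. For the other, write $s_i=x_{i-1}^{-1}x_i$; the product over a block of $\pi$ then telescopes.

For a non-crossing partition $\sigma$ of the corners, we have $\Mob(0_\ell,\sigma)=\sum_D(-1)^{|D|}$. Here $D$ ranges over the sets of pairwise non-crossing segments between corners whose connected components are the blocks of $\sigma$; segments may share endpoints. To check this, sum the right side over all partitions below a given $\sigma\neq0_\ell$. The terms cancel in pairs upon adding or removing a fixed segment between consecutive elements of one block of $\sigma$. This is the recursion that defines $\Mob$.

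Call a segment a \emph{chord} if its ends carry the same label. We have shown that
\begin{equation}\label{eq: chords}
K(w)=\sum_D(-1)^{|D|},\qquad\text{summed over all non-crossing sets $D$ of chords.}
\end{equation}

\emph{Step 2: cancellation.} Delete simple subwords from $w$ one at a time until nothing is left. This gives an admissible partition $\pi_0$ whose blocks spell simple words. For each two-element block $\{i<j\}$ of $\pi_0$, mark the chord $\{i-1,j\}$. If that block is $\{1,\ell\}$, mark the chord $\{1,\ell-1\}$ instead. The marked chords do not cross each other. Any segment that crosses the chord marked for $\{i,j\}$ separates side $i$ from side $j$.

Order the marked chords. If some marked chord is crossed by no member of $D$, add the first such chord to $D$, or remove it if it is present. This is a sign-reversing involution on those terms of \eqref{eq: chords}. So if $K(w)\neq0$, some $D$ crosses every marked chord. Its components form the complement of an admissible partition $\pi_1$, and $\pi_1$ separates the two elements of every two-element block of $\pi_0$.

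\emph{Step 3: counting.} There are at most $16^\ell$ pairs $(\pi_0,\pi_1)$. Fix one, and let $k$ be the number of two-element blocks of $\pi_0$. The letters in the larger blocks can be chosen in at most $\Lambda^{\ell-2k}$ ways. Fix these too.

There remain $k$ variables in $S$, and each block $P$ of $\pi_1$ imposes one equation on them. Each variable occurs in exactly two of the equations, once in each. If the equation for $P$ contains $k_P$ variables, its number of solutions has the form
\[
\tau\bigl(\lambda(g_0)A\lambda(g_1)\cdots A\lambda(g_{k_P})\bigr)\leq\norm{A}^{k_P}.
\]
Finner's inequality \cite{Fin} states that a sum of a product of functions, in which each variable enters exactly two factors, is at most the product of their $\ell^2$ norms. So there are at most $\prod_P\norm{A}^{k_P/2}=\norm{A}^k$ simultaneous solutions.

Thus at most $(16\max(\Lambda,\norm{A}^{1/2}))^\ell$ words have $K(w)\neq0$.
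\end{proof}

\begin{lemma}\label{lem: cycles}
For the standard generators of the surface group of genus $g\geq2$, we may take $\Lambda=4\cdot12^6$.
\end{lemma}

\begin{proof}
Here $p=q\geq8$. By \eqref{eq: Euler}, a simple cycle of length $\ell$ has $\ell\geq q$ and encloses at most $\ell$ vertices. The disc it bounds is therefore a planar map with at most $6\ell$ edges. A cycle starting at $o$ is determined by its first edge, its orientation, and this rooted map, because the map records the number of enclosed faces at each corner. There are at most $12^k$ rooted planar maps with $k$ edges \cite{Tut}. So the number of cycles is at most $2q\cdot2\cdot12^{6\ell}\leq(4\cdot12^6)^\ell$.
\end{proof}

\section{Conclusion of the main proofs}\label{sec: conclusion}

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
For $\zeta\in\C$, let $J(\zeta)=\int|v-\zeta|^{-1}\,d\nu(v)\in(0,\infty]$. Fix a regular $E\in I$. By \eqref{eq: cavity}, the limit $\Sigma(E+i0)$ almost surely exists and is finite. We claim that
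\begin{equation}\label{eq: no resonance}
J\bigl(\Sigma(E+i0)\bigr)<\infty\quad\text{almost surely.}
\end{equation}
Suppose this fails with probability $\rho>0$. Integrating \eqref{eq: cavity} over $V_o$ gives
\begin{equation}\label{eq: mean one}
1=\E r_o=\E\left[\frac{\widehat a(z)}{m}\,J(\Sigma(z))\right].
\end{equation}
Now $\widehat a(z)/m=r_o/|G(o,o)|$, and $G(o,o)$ almost surely has a finite limit. By Proposition \ref{prop: lower}, there is $\varepsilon>0$ such that $\PP(\widehat a(z)/m<\varepsilon)\leq\rho/4$ for all small $\eta$. By Fatou's lemma, $J$ is lower semicontinuous. So for every $T$ we have $\PP(J(\Sigma(z))\geq T)\geq3\rho/4$ for all small $\eta$. Then \eqref{eq: mean one} gives $1\geq\varepsilon T\rho/2$ for every $T$, which is impossible. This proves \eqref{eq: no resonance}.

Let $B$ be the set of $E\in I$ for which $\Sigma(E+i0)$ does not exist as a finite limit, or $J(\Sigma(E+i0))=\infty$. This set depends only on $(V_x)_{x\neq o}$. By Observation \ref{obs: regular}, \eqref{eq: no resonance} and Fubini's theorem, it is almost surely Lebesgue null. Since $\nu$ is absolutely continuous, Proposition \ref{prop: averaging} gives $\mu_v(B)=0$ for $\nu$-almost every $v$.

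Next, $\nu$-almost every $v$ is a Lebesgue point at which the density of $\nu$ is positive, and at such a point $J(v)=\infty$. For these $v$, the set $\{E\in I:\Sigma(E+i0)=v\}$ lies in $B$. By Proposition \ref{prop: averaging} again, the singular part of $\mu_v$ gives no mass to $I$.

So almost surely the spectral measure at $\delta_o$ is absolutely continuous on $I$. By transitivity the same holds at every $\delta_x$, and these vectors span $\ell^2(\cV)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
For $E\in I$, Proposition \ref{prop: tiling} gives \eqref{eq: ell1} with $c=\kappa-W-|E|>0$. The first assertion thus follows from Theorem \ref{thm: criterion}.

For (2), suppose first that $p=q$. Then $4q/(q-\iota)=q+\iota$, so $\kappa\geq\sqrt{q^2-4q}-2$. This exceeds $2\sqrt q\geq\norm{A}$ for $q\geq12$. For general $p$ and $q\geq43$, we have $\kappa\geq q-24>\sqrt{8q}\geq\norm{A}$. In both cases, $2W<\kappa-\norm{A}$ implies $\spec(H)\subseteq I$.

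For (1), it suffices to find $E_0\in\spec(A)$ with $|E_0|<\kappa$. Indeed, $\spec(H)$ then has a point within $W$ of $E_0$, and we may take $W_0=(\kappa-|E_0|)/2$. Part (2) covers $g\geq3$ and $q\geq43$. For $g=2$, the spectral measure of $A$ at $o$ has second moment $8$, so we can find $|E_0|\leq\sqrt8<\sqrt{32}-2=\kappa$.

Finally, fix $q\leq42$ and let $p\to\infty$. Then $\kappa\to q-2\geq1$. The girth is $p$ by \eqref{eq: Euler}, so the spectral measure of $A$ at $o$ converges to that of the $q$-regular tree. The latter gives positive mass to $(-1/2,1/2)$. Hence $E_0$ exists for all large $p$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: groups}]
Fix a finite symmetric generating set $S_0$ with $1\notin S_0$. The group contains a free subgroup of infinite rank. So for every even $k$ there is a set $S_1$ of size $k$, disjoint from $S_0$, consisting of a basis of a free subgroup together with its inverses. The Cayley graph for $S_0\cup S_1$ is nonamenable, and $A=A_0+A_1$, where $A_1$ is the adjacency operator of a $k$-regular forest.

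We have $\norm{A_1}\leq2\sqrt k$. Lemma \ref{lem: expansion} with $\alpha=1$ gives $\norm{A_1\psi}_1\geq(k-2)\norm{\psi}_1$. So \eqref{eq: ell1} holds whenever $|E|<k-2-|S_0|-W$. For large $k$ this interval contains $\spec(H)$, since $\norm{H}\leq2\sqrt k+|S_0|+W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: clean}]
Let $q=4g$ and $X=A/\sqrt q$. Then $\norm{X}\leq2$, $K_1(X)=0$ and $K_2(X)=1$. Proposition \ref{prop: cumulants} and Lemma \ref{lem: cycles} give $|K_\ell(X)|\leq(Cq^{-1/4})^\ell$ for $\ell\geq3$, with $C$ absolute. For large $g$ this is at most $100^{-\ell}$. Then $R(\zeta)=\sum_\ell K_\ell(X)\zeta^{\ell-1}$ is analytic for $|\zeta|<100$, and $|R(\zeta)-\zeta|\leq1$ for $|\zeta|\leq10$. We finish in the manner of \cite{BV}.

Let $\Omega$ be the component of $\{z:\operatorname{Im}z>0,\ |\mathcal C(z)|<10\}$ that contains the points with $|z|>3$. By \eqref{eq: Stein} and analytic continuation,
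\[
z=\frac{1}{\mathcal C(z)}+R(\mathcal C(z))\qquad\text{on }\Omega.
\]
A boundary point $z$ of $\Omega$ in the upper half-plane would have $|\mathcal C(z)|=10$, and hence $|z|>8$. But $|z|>8$ forces $|\mathcal C(z)|<1$. So $\Omega$ is the whole upper half-plane, and the spectral measure of $X$ at $o$ has density at most $10/\pi$. All the vectors $\delta_x$ have this same spectral measure, so the spectrum is purely absolutely continuous.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} A. Aggarwal and P. Lopatto, \emph{Mobility edge for the Anderson model on the Bethe lattice}, preprint, 2025.

\bibitem{AM} M. Aizenman and S. Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993).

\bibitem{ASW} M. Aizenman, R. Sims, and S. Warzel, \emph{Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}, Probab. Theory Related Fields 136 (2006).

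\bibitem{AW11} M. Aizenman and S. Warzel, \emph{Absence of mobility edge for the Anderson random potential on tree graphs at weak disorder}, EPL 96 (2011).

\bibitem{AW13} M. Aizenman and S. Warzel, \emph{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. 15 (2013).

\bibitem{AW16} M. Aizenman and S. Warzel, \emph{Boosted Simon--Wolff spectral criterion and resonant delocalization}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{AGS} N. Alon, S. Ganguly, and N. Srivastava, \emph{High-girth near-Ramanujan graphs with localized eigenvectors}, Israel J. Math. 246 (2021).

\bibitem{And} P. W. Anderson, \emph{Absence of diffusion in certain random lattices}, Phys. Rev. 109 (1958).

\bibitem{BV} H. Bercovici and D. Voiculescu, \emph{Superconvergence to the central limit and failure of the Cram\'er theorem for free random variables}, Probab. Theory Related Fields 103 (1995).

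\bibitem{BGIKS} R. Berinde, A. Gilbert, P. Indyk, H. Karloff, and M. Strauss, \emph{Combining geometry and combinatorics: a unified approach to sparse signal recovery}, Proc. 46th Allerton Conference, 2008.

\bibitem{CMB} A. Chen, J. Maciejko, and I. Boettcher, \emph{Anderson localization transition in disordered hyperbolic lattices}, Phys. Rev. Lett. 133 (2024).

\bibitem{CHV} E. Cs\'oka, V. Harangi, and B. Vir\'ag, \emph{Entropy and expansion}, Ann. Inst. Henri Poincar\'e Probab. Stat. 56 (2020).

\bibitem{Fin} H. Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. 20 (1992).

\bibitem{Fol} H. F\"ollmer, \emph{An entropy approach to the time reversal of diffusion processes}, in Stochastic Differential Systems, Springer, 1985.

\bibitem{Fra} M. Fr\k{a}czyk, \emph{Infinitesimal containment and sparse factors of iid}, preprint, 2025.

\bibitem{FHS} R. Froese, D. Hasler, and W. Spitzer, \emph{Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem}, Comm. Math. Phys. 269 (2007).

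\bibitem{HJL} O. H\"aggstr\"om, J. Jonasson, and R. Lyons, \emph{Explicit isoperimetric constants and phase transitions in the random-cluster model}, Ann. Probab. 30 (2002).

\bibitem{HS} Y. Higuchi and T. Shirai, \emph{Isoperimetric constants of $(d,f)$-regular planar graphs}, Interdiscip. Inform. Sci. 9 (2003).

\bibitem{Jek} D. Jekel, \emph{On counterexamples to the unification of free entropy}, arXiv:2610.27243, 2026.

\bibitem{KLW} M. Keller, D. Lenz, and S. Warzel, \emph{Absolutely continuous spectrum for random operators on trees of finite cone type}, J. Anal. Math. 118 (2012).

\bibitem{Kle} A. Klein, \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. 133 (1998).

\bibitem{KS} A. Klein and C. Sadel, \emph{Absolutely continuous spectrum for random Schr\"odinger operators on the Bethe strip}, Math. Nachr. 285 (2012).

\bibitem{KFH} A. Koll\'ar, M. Fitzpatrick, and A. Houck, \emph{Hyperbolic lattices in circuit quantum electrodynamics}, Nature 571 (2019).

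\bibitem{Leh} J. Lehec, \emph{Representation formula for the entropy and functional inequalities}, Ann. Inst. Henri Poincar\'e Probab. Stat. 49 (2013).

\bibitem{LN} R. Lyons and F. Nazarov, \emph{Perfect matchings as IID factors on non-amenable groups}, European J. Combin. 32 (2011).

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2016.

\bibitem{Moh} B. Mohar, \emph{Isoperimetric inequalities, growth, and the spectrum of graphs}, Linear Algebra Appl. 103 (1988).

\bibitem{NS} A. Nica and R. Speicher, \emph{Lectures on the Combinatorics of Free Probability}, Cambridge University Press, 2006.

\bibitem{OAI} OpenAI, \emph{A finite-entropy separation of microstates and nonmicrostates free entropy}, preprint, 2026.

\bibitem{Sad} C. Sadel, \emph{Anderson transition at two-dimensional growth rate on antitrees and spectral theory for operators with one propagating channel}, Ann. Henri Poincar\'e 17 (2016).

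\bibitem{SW} B. Simon and T. Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{Tut} W. T. Tutte, \emph{A census of planar maps}, Canad. J. Math. 15 (1963).

\end{thebibliography}

\end{document}
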